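# Gaussian waves and the eigenvectors of random regular graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Backhausz and Szegedy showed that an eigenvector of a random $d$-regular graph looks locally like a Gaussian wave function multiplied by an undetermined constant $\sigma\in[0,1]$. We prove that $\sigma=1$, which is the analogue of Berry's random wave conjecture for these graphs. For every fixed $d\ge3$, all nontrivial eigenvectors converge simultaneously, in all moments and at a polynomial rate. Orthogonal eigenvectors converge to independent waves.

In the bulk of the spectrum, Gaussian behavior with variance $1$ holds for every vector that satisfies the eigenvector equation with error $o(1/\log n)$, and this threshold is sharp. We also determine the size of the independent set formed by the local maxima of an eigenvector, and the number of its nodal domains.

## 1. Introduction

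### 1.1. Eigenvectors and Gaussian wave functions

Fix $d\ge3$, and let $T_d$ be the $d$-regular tree with root $o$. A *Gaussian wave function* with eigenvalue $\lambda$ is an automorphism-invariant centered Gaussian process on $T_d$ such that $\sum_{y\sim x}\Psi(y)=\lambda\Psi(x)$ at every vertex. For each $\lambda\in[-d,d]$ there is exactly one with variance $1$ [8], and we denote it by $\Psi_\lambda$. Its covariance at distance $k$ is $\varphi_\lambda(k)$, where $\varphi_\lambda$ is the radial solution of the same equation with $\varphi_\lambda(0)=1$. Harangi and Virág [14] constructed such processes on all infinite transitive graphs and used them to find large independent sets.

Let $G$ be a uniformly random $d$-regular graph on $n$ vertices, with adjacency matrix $A$. A unit vector $\psi\in\mathbb R^n$ defines an invariant process on the tree:
$$X=\sqrt n\,\psi\circ\pi,$$
where $\pi:T_d\to G$ is a uniformly random covering map. Thus $\pi(o)$ is a uniform vertex, and $X$ records the values of $\sqrt n\,\psi$ around it. When there are several vectors, we use the same $\pi$ for all of them.

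If $\psi$ is an eigenvector with eigenvalue $\lambda$, is $X$ close to $\Psi_\lambda$? Elon [11] conjectured that it is, in analogy with Berry's conjecture for chaotic quantum systems [5].

Backhausz and Szegedy [3] proved that $X$ is weakly close to $\sigma\Psi_\lambda$ for some $\sigma\in[0,1]$; see [10] for an extension to other random graphs. This leaves open the possibility that part of the $\ell_2$ mass, or all of it, sits on $o(n)$ vertices. The delocalization theorem of Huang and Yau [16] does not exclude this either, since it allows a support of size $n/(\log n)^C$. He, Huang and Yau [15] proved that $\sigma=1$ for the eigenvectors at the edge of the spectrum. For growing degrees, see [6]. A recent preprint [17] proves GOE statistics for the eigenvalues at a fixed bulk energy. We do not use it, and have not checked what its proof yields for the eigenvectors near that energy.

We answer the question for all eigenvectors at once. An eigenvector is *nontrivial* if it is orthogonal to the constants.

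**Theorem 1.** *Fix $t\ge1$ and a polynomial $P$ in finitely many of the values of $t$ functions on $T_d$. There is $c>0$ such that the following holds with high probability. For all orthonormal nontrivial eigenvectors $\psi_1,\dots,\psi_t$ of $G$, with eigenvalues $\lambda_1,\dots,\lambda_t$,*
$$\bigl|\mathbb E P(X_1,\dots,X_t)-\mathbb E P(\Psi_{\lambda_1},\dots,\Psi_{\lambda_t})\bigr|\le n^{-c},$$
*where the $t$ Gaussian wave functions are independent.*

The first expectation is over $\pi$ only. In particular, for each $q<\infty$, all nontrivial unit eigenvectors satisfy
$$\|\psi\|_q=(1+o(1))\,(\mathbb E|Z|^q)^{1/q}\,n^{1/q-1/2},\qquad Z\sim N(0,1).$$

The idea of the proof is to add Gaussian noise to the eigenvector and count colorings. The count gives an entropy inequality, which says that noisy observations on a ball reveal no more about the values near an edge than the observations near that edge do. Counting, smoothing and differentiating the entropy along the heat flow all come from [3]. We take the noise from the resolvent of $G$. Its entropy is a determinant that can be computed, and this makes the inequality sharp up to an error $n^{-c}$. Such precision detects entries that are invisible in a weak limit.

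### 1.2. Approximate eigenvectors

The theorem of [3] applies to all unit vectors with $\|(A-\lambda)\psi\|=o(1)$, and for these $\sigma$ can really be $0$. We find the scale at which this stops happening.

**Theorem 2.** *Fix $\kappa>0$, a finite set $D\subset T_d$ and a sequence $\varepsilon_n\to0$. With high probability, the law of $X|_D$ is within $o(1)$ of the law of $\Psi_\lambda|_D$ in the quadratic Wasserstein distance, uniformly over all $|\lambda|\le2\sqrt{d-1}-\kappa$ and all unit vectors $\psi$ with*
$$\|(A-\lambda)\psi\|\le\frac{\varepsilon_n}{\log n}.$$
*The statement is false if $\varepsilon_n$ is replaced by any positive constant.*

So every unit vector in a bulk spectral window of width $o(1/\log n)$ is asymptotically a Gaussian wave function with variance $1$. We do not determine the corresponding threshold at the spectral edges.

### 1.3. Independent sets and nodal domains

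The strict local maxima of a function on a graph form an independent set. Following [14], let $q_d(\lambda)$ be the probability that $o$ is a strict local maximum of $\Psi_\lambda$.

A *nodal domain* of $\psi$ is a connected component of $\{\psi>0\}$ or of $\{\psi<0\}$. Let $\nu_d(\lambda)=\mathbb E[1/|C_o|]$, where $C_o$ is the nodal domain of $\Psi_\lambda$ containing $o$.

**Theorem 3.** *With high probability, every nontrivial eigenvector of $G$, with eigenvalue $\lambda$, has $(q_d(\lambda)+o(1))n$ strict local maxima and $(\nu_d(\lambda)+o(1))n$ nodal domains. Moreover, $\nu_d(\lambda)>0$ for $-d<\lambda<2\sqrt{d-1}$.*

For example, the eigenvector of the least eigenvalue of a random cubic graph yields an independent set of density $q_3(-2\sqrt2)\approx0.4298$. This is the value obtained in [14] on the infinite tree. The growth of the number of nodal domains was observed numerically in [9, 11]. A lower bound $n/(\log n)^C$ was proved in [12] for sufficiently negative eigenvalues.

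## 2. Gaussian noise and an entropy inequality

We write $H$, $h$ and $I$ for Shannon entropy, differential entropy and mutual information. Constants $C$ may change from line to line.

We use the following results of Huang and Yau.

**Theorem 2.1** ([16], Theorems 1.2–1.4 and 4.2). *There are $b,C>0$ such that, for every fixed $R$, the following hold with high probability.*

1. *Each nontrivial eigenvalue is within $n^{-b}$ of the corresponding quantile of the Kesten–McKay law.*
2. *Each unit eigenvector satisfies $\|\psi\|_\infty\le(\log n)^C/\sqrt n$.*
3. *For all but $n^{1-b}$ vertices, the ball of radius $R$ is a tree, and the entries of $(z-A)^{-1}$ indexed by this ball are within $n^{-b}$ of the corresponding entries for $T_d$, whenever $|\operatorname{Re}z|\le d$ and $n^{-b}\le\operatorname{Im}z\le1$.*

### 2.1. Noise on the tree

Let $z=\lambda+i\eta$ with $|\lambda|\le d$ and $0<\eta\le1$. Define $m$ and $\beta$ by
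$$z=\frac1m+(d-1)m,\qquad |m|^2<\frac1{d-1},\qquad \beta=\frac1{|m|^2}-(d-1)=\frac{\eta}{|\operatorname{Im}m|}.$$
Then $\eta\le\beta\le C$. For a complex function $g$ on a $d$-regular graph and neighbors $x,y$, put
$$f_g(x,y)=g(x)-m\,g(y),\qquad w_g=\beta^{-1/2}(z-A)g.$$
The first expression is the usual passage to nonbacktracking eigenfunctions; see, for example, [1]. Direct substitution gives
$$f_g(x,y)=m\Bigl(\sqrt\beta\,w_g(x)+\sum_{x'\sim x,\ x'\ne y}f_g(x',x)\Bigr).\tag{1}$$

We identify $\mathbb C$ with $\mathbb R^2$. A standard complex Gaussian has independent $N(0,1)$ real and imaginary parts. The *noise* on a $d$-regular graph is
$$\xi=\sqrt\beta\,(z-A)^{-1}\zeta,$$
where $\zeta$ is an i.i.d. standard complex Gaussian field. The real and imaginary parts of $\xi$ are independent, each with covariance matrix
$$\beta\bigl((A-\lambda)^2+\eta^2\bigr)^{-1}=-\frac\beta\eta\operatorname{Im}(z-A)^{-1}.\tag{2}$$
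The spectrum of this matrix lies in $[\eta/C,\;C/\eta^2]$.

Let $D$ be a finite subtree of $T_d$ in which every vertex has degree $1$ or $d$. The *coordinates* of a function $g$ on $D$ are the numbers $w_g(x)$ for interior vertices $x$, and the numbers $f_g(x,y)$ for leaves $x$, where $y$ is the neighbor of $x$ in $D$. By (1), the coordinates determine $f_g$ on all directed edges of $D$. Hence they determine $g$, through a linear map with bounded coefficients.

**Lemma 2.2.** *On $T_d$, the coordinates of $\xi|_D$ are independent standard complex Gaussians. If $D$ has $j$ interior vertices, then*
$$h(\xi|_D)=|D|\log(2\pi e)-2\log|1-m^2|+j\log(\beta|m|^2).$$

*Proof.* We have $w_\xi=\zeta$. The resolvent of the tree has entries $m^{1+\operatorname{dist}(x,u)}/(1-m^2)$. Therefore
$$f_\xi(x,y)=\sqrt\beta\sum_u m^{1+\operatorname{dist}(x,u)}\zeta(u),$$
where $u$ runs over the side of the edge $xy$ that contains $x$. The squared moduli of the coefficients sum to $1$. Different coordinates involve disjoint sets of vertices, so they are independent.

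For a single edge, the coordinate map has determinant $1-m^2$. By (1), turning a leaf into an interior vertex multiplies the modulus of the determinant by $1/(\sqrt\beta\,|m|)$. The entropy formula follows. ∎

### 2.2. The inequality

Fix $R\ge1$. Let $B$ be the ball of radius $R$ around $o$, and let $u_1,\dots,u_d$ be the neighbors of $o$. Let $E_i$ consist of the vertices within distance $R-1$ of the edge $ou_i$, and write $E=E_1$. Note that $|B|-\frac d2|E|=1$. The same identity holds for the numbers of interior vertices.

For functions with $t$ components we use parameters $z_a=\lambda_a+i\eta$, $1\le a\le t$, and an independent noise in each component. A function $X:V(G)\to\mathbb R^t$ is identified with the process $X\circ\pi$. Put
$$I_D(r)=I\bigl(X|_D\,;\ \sqrt r\,X|_D+\xi|_D\bigr),$$
where $\xi$ is the noise on $T_d$, independent of $\pi$.

**Proposition 2.3.** *There is $c=c(d,R,t)>0$ such that, with high probability,*
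$$\frac d2\,I_E(r)-I_B(r)\le n^{-c}$$
*for all $\lambda_a\in[-d,d]$, all $\eta\in[n^{-c},1]$, all $r\in[0,1]$ and all $X$ with $\mathbb E|X(o)|^2\le t$.*

*Proof.* We may assume $r=1$. Let $\xi^G$ be the noise on $G$. Set $Y=X+\xi^G$ on $G$, and $U=X+\xi$ on $T_d$.

Partition $\mathbb C^t$ into cubes of side $\rho=n^{-a}$, and let $[y]$ be the cube containing $y$. Put $\hat y=[y]$ if this cube lies in $[-n^a,n^a]^{2t}$, and $\hat y=*$ otherwise. Choose $a>0$ so small that the resulting alphabet $\mathcal A$ satisfies $|\mathcal A|^{|B|}\le n^{1/10}$. Then choose $c$ much smaller than $a$ and $b$. We call an error *negligible* if it is $O(n^{-2c})$.

Let $\mu_D$ be the law of $\hat Y\circ\pi$ on $D$, conditionally on $Y$. The counting bound in Lemma A.1 gives
$$\frac1nH(\hat Y)\le\mathbb E H(\mu_B)-\frac d2\,\mathbb E H(\mu_E)+O(n^{-1/2}).\tag{3}$$
We convert this into an inequality for differential entropies in four steps.

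*Concentration.* Each probability $\mu_E(\omega)$ is an average, over vertices $v$, of $[0,1]$-valued functions of the noise in the ball around $v$. The maximal correlation of two jointly Gaussian vectors is their largest canonical correlation. So the covariance of two such functions is at most $C/\eta$ times the largest entry of (2) between the two balls. Each row of (2) has $\ell_1$ norm at most $C\sqrt n/\eta^2$. Hence
$$\operatorname{var}\mu_E(\omega)\le C\eta^{-3}n^{-1/2}.$$
The expected total variation distance between $\mu_E$ and $\mathbb E\mu_E$ is therefore $O(n^{-1/10})$. On an alphabet of polynomial size, a total variation error $\epsilon$ changes entropy by $O(\epsilon\log(n/\epsilon))$. Thus $\mathbb EH(\mu_E)=H(\mathbb E\mu_E)$ up to a negligible error. By concavity, $\mathbb EH(\mu_B)\le H(\mathbb E\mu_B)$.

*Comparison with the tree.* By Theorem 2.1(3) and (2), on all but $n^{1-b}$ balls the law of $\xi^G$ is within $Cn^{-b}\eta^{-2}$ of that of $\xi|_B$ in total variation. So for $D=B,E$ we may replace $H(\mathbb E\mu_D)$ by $H(\hat U|_D)$, with a negligible error.

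*Truncation.* Let $y$ be a value of $Y$ or $U$, and let $p$ be the probability that $\hat y=*$. Since $\mathbb E|y|^2\le n^C$, the conditional entropy of $[y]$ given $\hat y$ is $O(p\log(n/p))$. The average of $p$ over the vertices is $O(\eta^{-2}n^{-2a})$. Thus the hats may be replaced by brackets in all three terms of (3), again with a negligible error.

*Discretization.* For a random vector $V\in\mathbb R^N$ with Fisher information $J(V)$,
$$h(V)\le H([V])+N\log\rho\le h(V)+C\rho^2J(V).$$
The second inequality is the logarithmic Sobolev inequality on each cube. We apply the first to $Y$ and $U|_E$, and the second to $U|_B$, for which $J\le C/\eta$. The terms containing $\log\rho$ cancel because $|B|-\frac d2|E|=1$.

Since $h(Y)=h(\xi^G)$, we have shown that, up to a negligible error,
$$\frac1nh(\xi^G)\le h(U|_B)-\frac d2\,h(U|_E).\tag{4}$$

It remains to compute the left-hand side. For one component it equals
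$$\log(2\pi e\beta)-\frac2n\log|\det(z-A)|.$$
The logarithmic potential of the Kesten–McKay law at $z$ is
$$-\log|m|-\Bigl(\frac d2-1\Bigr)\log|1-m^2|,$$
as one checks by differentiating in $z$ and comparing at infinity. By Theorem 2.1(1), this equals $\frac1n\log|\det(z-A)|$ up to a negligible error. Lemma 2.2 now identifies the left-hand side of (4) with $h(\xi|_B)-\frac d2h(\xi|_E)$, with the same accuracy. Finally, $I_D(1)=h(U|_D)-h(\xi|_D)$. ∎

## 3. Eigenvectors

### 3.1. Two estimators

Write the coordinates of $X|_B$ as
$$\mathbf x=(F_1,\dots,F_d,w),$$
where $F_i$ collects the leaf coordinates in the branch of $u_i$, and $w$ collects the interior coordinates. By Lemma 2.2, observing $\sqrt rX+\xi$ on $B$ amounts to observing $\sqrt r\,\mathbf x$ plus a standard Gaussian vector.

Let $P_i$ be the linear map from the coordinates on $B$ to the coordinates on $E_i$. It takes the standard Gaussian measure to the standard Gaussian measure. Hence $\Pi_i=P_i^*P_i$ is an orthogonal projection. Its range contains the block $F_i$.

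Let $\hat F_i^B$ and $\hat F_i^E$ be the conditional expectations of $F_i$ given the noisy observations on $B$ and on $E_i$, respectively. Put
$$\delta(r)=\sum_{i=1}^d\mathbb E\bigl|\hat F_i^B-\hat F_i^E\bigr|^2.$$

**Lemma 3.1.** *On the event of Proposition 2.3,*
$$\int_0^1\delta(r)\,dr\le2n^{-c}+\mathbb E|w|^2.$$

*Proof.* The derivative of mutual information in a Gaussian channel is half the minimum mean square error [13]. Therefore
$$2I_B'(r)\le\sum_i\mathbb E|F_i-\hat F_i^B|^2+\mathbb E|w|^2.$$
An automorphism reversing the edge $ou_i$ exchanges $F_i$ with the other half of the leaf coordinates of $E_i$. By invariance,
$$2I_E'(r)\ge2\,\mathbb E|F_i-\hat F_i^E|^2$$
for each $i$. By orthogonality of conditional expectations, it follows that
$$\frac d2I_E'(r)-I_B'(r)\ge\frac12\delta(r)-\frac12\mathbb E|w|^2.$$
Integrate and apply Proposition 2.3. ∎

### 3.2. Moments

*Proof of Theorem 1.* Put $X=(X_1,\dots,X_t)$ and $\Psi=(\Psi_{\lambda_1},\dots,\Psi_{\lambda_t})$. Both processes are centered. The matrix counting nonbacktracking walks of length $k$ is a polynomial in $A$, so
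$$\mathbb E X_a(x)X_{a'}(y)=\mathbf 1_{\{a=a'\}}\,\varphi_{\lambda_a}(\operatorname{dist}(x,y)).$$
Thus the moments of $X$ and $\Psi$ of order at most $2$ agree exactly.

Call a quantity *polynomially small* if it is bounded by a negative power of $n$, uniformly in the eigenvectors. We prove that the moments of order $k\ge3$ on the ball of radius $R$ differ by a polynomially small amount. We use induction on $k$ and, for fixed $k$, on $R$.

Take $z_a=\lambda_a+i\eta$ with $\eta=n^{-c}$. By Theorem 2.1(1), each $\beta_a$ tends to $0$. Since $(z_a-A)X_a=i\eta X_a$ and $\beta_a\ge\eta$, we have
$$|w|\le\sqrt\eta\,\bigl|X|_B\bigr|.\tag{5}$$
By Theorem 2.1(2), $|\mathbf x|\le M$ for some $M=(\log n)^C$. Let $\mathbf x^*$ be the coordinate vector of $\Psi|_B$, and define the homogeneous polynomial
$$Q(\theta)=\mathbb E\langle\theta,\mathbf x\rangle^k-\mathbb E\langle\theta,\mathbf x^*\rangle^k.$$
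It suffices to show that $\|Q\|$ is polynomially small, where $\|\cdot\|$ is any fixed norm on polynomials of this degree. Let $\epsilon$ be the largest difference between corresponding moments of $\mathbf x$ and $\mathbf x^*$ of order less than $k$. By induction, $\epsilon$ is polynomially small.

The density of the noisy observation with respect to the standard Gaussian measure $\gamma$ is
$$L(y)=\mathbb E\,e^{\sqrt r\langle y,\mathbf x\rangle-r|\mathbf x|^2/2}=\sum_{j\ge0}\frac{r^{j/2}}{j!}\,\mathbb E\,{:}\langle y,\mathbf x\rangle^j{:}\,.$$
Here the colons denote Wick ordering, so the $j$th term is a Hermite polynomial of degree $j$. Define $L^*$, $L_i$ and $L_i^*$ in the same way from $\mathbf x^*$, $\Pi_i\mathbf x$ and $\Pi_i\mathbf x^*$. Write $\nabla_i$ for the gradient in the block $F_i$. Then
$$\sqrt r\,\bigl(\hat F_i^B-\hat F_i^E\bigr)=\nabla_i\log L-\nabla_i\log L_i.$$

Suppose that $\sqrt rM$ is small. By Jensen's inequality, all four densities are at least $1/2$. In particular,
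$$\|\nabla_i\log L-\nabla_i\log L_i\|_{L^2(\gamma)}^2\le2r\delta(r).\tag{6}$$

Hypercontractivity gives
$$\bigl\|{:}\langle y,x\rangle^j{:}\bigr\|_{L^4(\gamma)}\le3^{j/2}\sqrt{j!}\,|x|^j,$$
and there is a corresponding bound for the gradient. Summing the series, we obtain
$$L-L^*=\frac{r^{k/2}}{k!}\,{:}Q{:}+O\bigl(\epsilon+(\sqrt rM)^{k+1}\bigr)$$
in $L^4(\gamma)$, together with first derivatives. Also $\|L-1\|_4=O(\sqrt rM)$. Since $\mathbf x^*$ is Gaussian, $\nabla\log L^*$ is a linear function, with coefficients $O(r)$. The identity
$$\nabla\log L-\nabla\log L^*=\frac{\nabla(L-L^*)-(L-L^*)\nabla\log L^*}{L}$$
and Hölder's inequality now give
$$\nabla_i\log L=\text{(a linear function)}+\frac{r^{k/2}}{k!}\,{:}\nabla_iQ{:}+O\bigl(\epsilon+(\sqrt rM)^{k+1}\bigr)$$
in $L^2(\gamma)$. The same expansion holds for $L_i$, with $(\nabla_iQ)\circ\Pi_i$ in place of $\nabla_iQ$.

Subtract the two expansions and project onto Hermite polynomials of degree $k-1$. Since $k-1\ge2$, the linear functions disappear. By (6),
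$$\|\nabla_iQ-(\nabla_iQ)\circ\Pi_i\|\le Cr^{-k/2}\bigl(\sqrt{r\delta(r)}+\epsilon\bigr)+C\sqrt r\,M^{k+1}.\tag{7}$$
By Lemma 3.1 and (5), every interval $[r_0/2,r_0]\subset(0,1]$ contains an $r$ with $r\delta(r)\le Cn^{-c}$. Take $r_0=n^{-c'}$ with $c'>0$ sufficiently small. Then the right-hand side of (7) is polynomially small.

We have some further information on $Q$:

- By (5) and its analogue for $\Psi$, the gradient $\nabla_wQ$ is polynomially small.
- If $R=1$, then $Q\circ P_i^*$ is symmetric under the exchange of the two coordinates of the edge $E_i$, by invariance.
- If $R\ge2$, then the restriction of $Q$ to the coordinates of the ball of radius $R-1$ is polynomially small, by induction. So is its restriction to each block $F_i$, because $F_i$ depends only on the ball of radius $R-1$ around $u_i$.

Lemma A.2 shows that these facts, together with (7), make $\|Q\|$ polynomially small. ∎

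### 3.3. Independent sets and nodal domains

*Proof of Theorem 3.* A Gaussian law is determined by its moments, and the law of $\Psi_\lambda$ is continuous in $\lambda$. So Theorem 1 gives weak convergence on every ball, uniformly over the eigenvectors.

For $|\lambda|<d$, the process $\Psi_\lambda$ almost surely has no zeros and no ties between neighbors. This gives the statement about local maxima. The number of nodal domains is $\sum_v1/|C_v|$, summed over the vertices where $\psi\ne0$. Each term is determined up to $1/R$ by the signs in the ball of radius $R$ around $v$, and all but $o(n)$ of these balls are trees. Letting $R\to\infty$ gives the second statement.

If $\lambda<2\sqrt{d-1}$, then $\varphi_\lambda(k)<0$ for some $k$. The support of $\Psi_\lambda$ on the ball of radius $k$ contains the covariance vector $x\mapsto\varphi_\lambda(\operatorname{dist}(o,x))$. Hence, with positive probability, $\Psi_\lambda$ is positive at $o$ and negative on the whole sphere of radius $k$. On this event $C_o$ is finite. ∎

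## 4. Approximate eigenvectors

Throughout this section $R=t=1$, the vector $\psi$ is as in Theorem 2, and constants may depend on $\kappa$. The component of $\psi$ along the constants has norm $O(\varepsilon_n/\log n)$, so we may remove it. We may also assume $\varepsilon_n\ge1/\log n$.

Take $\eta=\varepsilon_n/\log n$ and $z=\lambda+i\eta$. Since $\lambda$ is in the bulk, $|\operatorname{Im}m|\ge1/C$. Therefore $\beta\le C\eta$ and $\mathbb E|w|^2\le C\eta$. As $X$ is real,
$$|f_X(x,y)|^2\asymp X(x)^2+X(y)^2.\tag{8}$$
Write $f=f_X(u_1,o)$. Our goal is to prove that $|f|^2$ is uniformly integrable. Let $c$ be the constant of Proposition 2.3.

### 4.1. Entries of moderate size

**Proposition 4.1.** *For $2\le K\le n^{c/3}$,*
$$\mathbb E\bigl[|f|^2;\ K\le|f|^2\le n^{c/3}\bigr]\le C\bigl(\varepsilon_n+(\log K)^{-1/2}\bigr).$$

*Proof.* We may assume that $K$ is large. Put
$$N=|\mathbf x|^2=\sum_i|F_i|^2+|w|^2,\qquad N_i=|\Pi_i\mathbf x|^2\le N,\qquad \theta(r)=\frac2r\log\frac1r.$$
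Let $r_1=n^{-c/2}$. Define $r_0$ by $2\theta(r_0)=K/C_1$, where $C_1$ is a large constant. Write $\Theta=\varepsilon_n+(\log K)^{-1/2}$.

Lemma A.3 approximates $I_B(r)$ by $\frac r2\mathbb E\min(N,\theta(r))$, and likewise $I_E(r)$. Integrating Proposition 2.3 against $dr/r^2$ therefore gives
$$\int_{r_1}^{r_0}\Bigl(\frac d2\,\mathbb E\min(N_1,\theta)-\mathbb E\min(N,\theta)\Bigr)\frac{dr}r\le C\Theta.$$
Reversing an edge exchanges its two coordinates, so
$$\frac d2\,\mathbb E\min(N_1,\theta)=\sum_i\mathbb E\bigl[|F_i|^2\min(1,\theta/N_i)\bigr].$$
Also $\min(N,\theta)\le\sum_i|F_i|^2\min(1,\theta/N)+|w|^2$, and $\mathbb E|w|^2\log(1/r_1)\le C\varepsilon_n$. Hence
$$\int_{r_1}^{r_0}\mathbb E\sum_i|F_i|^2\Bigl(\min\Bigl(1,\frac\theta{N_i}\Bigr)-\min\Bigl(1,\frac\theta N\Bigr)\Bigr)\frac{dr}r\le C\Theta.$$
The expression in parentheses is nonnegative. It is at least $(N-N_i)/(8N)$ when $N/2\le\theta\le3N/4$. Since $|dr/r|\ge\frac12|d\theta/\theta|$, we obtain
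$$\mathbb E\Bigl[\sum_i|F_i|^2\,\frac{N-N_i}N\,;\ \frac K{C_1}\le N\le n^{c/2}\Bigr]\le C\Theta.\tag{9}$$

Let $V$ be the sum of squared deviations of $X(u_1),\dots,X(u_d)$ from their mean. Let $V_i$ be the same quantity with $u_i$ omitted. The projection $\Pi_i$ annihilates the deviations among the $F_j$, $j\ne i$, so $N-N_i\ge V_i$. Since $d\ge3$, we have $V\le C(V_i+V_j)$ whenever $i\ne j$. We claim that
$$V\le C\Bigl(|w|^2+\sum_i|F_i|^2\,\frac{N-N_i}N\Bigr).\tag{10}$$
This is clear if $|w|^2\ge N/2$. Otherwise $N\asymp X(o)^2+\sum_iX(u_i)^2$ by (8), and the eigenvector equation at $o$ holds with error $O(\sqrt{\eta N})$. Then either $X(o)^2\ge N/C$, or at least two neighbors satisfy $X(u_i)^2\ge N/C$. In both cases two indices have $|F_i|^2\ge N/C$, and (10) follows.

Now regard $N$ and $W=V+|w|^2$ as functions of the central vertex. Note that $W\le CN$. For an edge $xy$,
$$\Bigl|X(y)-\frac\lambda dX(x)\Bigr|^2\le CW(x),$$
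and the same holds with $x$ and $y$ exchanged. Since $|\lambda|/d$ is bounded away from $1$, (8) gives
$$|f_X(x,y)|^2\le C\max(W(x),W(y)).$$

Suppose that $K\le|f_X(x,y)|^2\le n^{c/3}$. If $C_1$ is large enough, the endpoint attaining the maximum has $N\ge K/C_1$. Endpoints with $N\le n^{c/2}$ contribute at most $C\Theta$ to the expectation, by (9) and (10). The others contribute at most $Cn^{c/3}\,\mathbb P(N>n^{c/2})\le Cn^{-c/6}$. ∎

### 4.2. Large entries

The remaining entries are too rare for the entropy inequality to detect. However, they lie on a subgraph that is almost a forest, and we can follow their mass outward. Lower bounds on the support of eigenvectors of large-girth graphs rest on a related spreading effect [7].

**Proposition 4.2.** *We have $\mathbb E\bigl[|f|^2;\ |f|^2>n^{c/4}\bigr]=o(1)$.*

*Proof.* Sum $\tau\,\mathbb P(|f|^2>\tau)$ over the powers of two $\tau\in[n^{c/8},n^{c/4}]$. The sum is at most
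$$2\,\mathbb E\bigl[\min(|f|^2,n^{c/4});\ |f|^2>n^{c/8}\bigr],$$
which is $o(1)$ by Proposition 4.1 and Markov's inequality. So we can choose one such $\tau$ for which the number $S$ of directed edges with $|f_X|^2>\tau$ satisfies
$$\tau S=o(n/\log n).\tag{11}$$

With high probability, every set of $s\le n^{1-c/9}$ vertices spans at most $(1+\delta)s$ edges, where $\delta=C_2/\log n$. Indeed, the expected number of exceptions of size $s$ is at most $(C(s/n)^\delta)^s\le2^{-s}$ if $C_2$ is large. For each fixed $s$, the probability that some set spans more than $s$ edges tends to $0$.

Consider the edges on which $|f_X|^2>\tau$ in at least one direction. By the density bound and Hall's theorem, they have a fractional orientation $\omega\ge0$ with
$$\omega(x,y)+\omega(y,x)=1,\qquad\sum_y\omega(x,y)\le1+\delta.$$
Put $\omega=0$ on all other edges.

Let $\alpha=2-C_3/\log n$, with $C_3$ to be chosen, and define
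$$\Phi(u)=(u^\alpha-\tau^{\alpha/2})_+,\qquad\Phi_{xy}=\Phi(|f_X(x,y)|),\qquad\gamma=(d-1)^{1-\alpha/2}.$$
Put $e(x)=|(z-A)X(x)|$. By (1) and the convexity of $\Phi$,
$$(d-1)\,\Phi\Bigl(\frac{|f_X(x,y)|}{\sqrt{d-1}}\Bigr)\le\sum_{x'\sim x,\ x'\ne y}\Phi\bigl(|f_X(x',x)|+e(x)\bigr).$$
The left-hand side is at least $\gamma\Phi_{xy}-d\tau\mathbf 1_{\{|f_X(x,y)|^2>\tau\}}$. On the right we use $\Phi(u+e)\le\Phi(u)+2(u+e)e$. By Cauchy–Schwarz, the resulting errors sum to $O(\eta n)$.

Multiply by $\omega(x,y)$ and sum over directed edges. A nonzero term $\Phi_{x'x}$ receives total weight at most
$$1+\delta-\omega(x,x')=\omega(x',x)+\delta.$$
Hence
$$(\gamma-1)\sum\omega(x,y)\Phi_{xy}\le\delta\sum\Phi_{xy}+C(\tau S+\eta n).$$

By (8), $|f_X(x,y)|\asymp|f_X(y,x)|$. Therefore
$$\sum\omega(x,y)\Phi_{xy}\ge c_1\sum\Phi_{xy}-\tau S,$$
where $c_1>0$ does not depend on $C_3$. Choose $C_3$ so large that $c_1(\gamma-1)\ge2\delta$. Then (11) gives
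$$\sum\Phi_{xy}\le C(\log n)(\tau S+\eta n)=o(n).$$
Finally, $u^2\le e^{C_3}u^\alpha$ for $1\le u\le n$. So the sum of $|f_X|^2$ over the $S$ directed edges is at most $e^{C_3}(\sum\Phi_{xy}+\tau S)=o(n)$. ∎

### 4.3. Convergence and sharpness

*Proof of Theorem 2.* Propositions 4.1 and 4.2, together with (8), give
$$\mathbb E\bigl[X(o)^2;\ X(o)^2\ge K\bigr]\le C(\log K)^{-1/2}+o(1)$$
for each fixed $K\ge2$, uniformly in $\psi$ and $\lambda$.

The theorem of Backhausz and Szegedy [3] states that, with high probability, every unit vector orthogonal to the constants with $\|(A-\lambda)\psi\|=o(1)$ gives a process $X$ that is weakly $o(1)$-close to $\sigma\Psi_\lambda$ for some $\sigma\in[0,1]$. Since $\mathbb EX(o)^2=1$, uniform integrability forces $\sigma=1-o(1)$. Weak convergence together with convergence of second moments is convergence in the quadratic Wasserstein distance.

For sharpness, let $\psi_0$ be a unit eigenvector with eigenvalue $\lambda$ in the bulk. With high probability, $G$ contains a ball of radius $\ell=\lfloor c_2\log n\rfloor$ that is a tree and has at most $\sqrt n$ vertices, for a suitable $c_2>0$. On this ball consider the radial function $(1-k/\ell)\varphi_\lambda(k)$, where $k$ is the distance from the center, and extend it by zero.

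In the bulk, $(d-1)^{k/2}\varphi_\lambda(k)$ is a sinusoid in $k$. So this function has squared norm of order $\ell$, and its image under $A-\lambda$ has squared norm $O(1/\ell)$. Its normalization $\psi_1$ therefore satisfies $\|(A-\lambda)\psi_1\|\le C/\log n$. By Theorem 2.1(2), $\langle\psi_0,\psi_1\rangle=o(1)$.

For fixed $\varepsilon\in(0,1)$, the normalization of $\sqrt{1-\varepsilon^2}\,\psi_0+\varepsilon\psi_1$ has error at most $C\varepsilon/\log n$. Its process is weakly close to $\sqrt{1-\varepsilon^2}\,\Psi_\lambda$, and hence not to $\Psi_\lambda$. ∎

## Appendix

The first lemma is the usual first moment bound [2, 3], with an explicit error term. For a coloring $\chi:V(G)\to\mathcal A$, let $\mu_D$ be the law of $\chi\circ\pi$ on $D$, and put
$$\mathcal F(\chi)=H(\mu_B)-\frac d2H(\mu_E).$$

**Lemma A.1.** *Let $\mathcal A$ be a finite alphabet, which may depend on $n$. With high probability, every random coloring $\chi$ of $G$ satisfies*
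$$H(\chi)\le n\,\mathbb E\mathcal F(\chi)+C|\mathcal A|^{|B|}\log n.$$

*Proof.* We work in the configuration model, which is simple with probability bounded away from zero.

A *branch* is the isomorphism class of the colored tree with $R$ levels on one side of an edge of the universal cover. Label each vertex by its color and the ordered list of the $d$ branches leading away from it. Give each half-edge the ordered pair of branches on its two sides. This pair is determined by the label of the vertex, and matched half-edges have reversed pairs.

Fix the empirical distribution $p$ of the labels, and let $q$ be the induced distribution of the pairs. There are at most $e^{nH(p)}$ such labelings. By Stirling's formula, a uniform pairing is compatible with a given one with probability at most
$$\exp\Bigl(-\frac{dn}2H(q)+O(|\mathcal A|^{|B|}\log n)\Bigr).$$

Let $\bar p$ be obtained from $p$ by randomly permuting the branches, so that $H(p)\le H(\bar p)$. Let $\varkappa$ be the average logarithm of the number of distinct colorings that represent a branch. Then $H(\mu_B)=H(\bar p)+d\varkappa$ and $H(\mu_E)=H(q)+2\varkappa$. Hence
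$$H(p)-\frac d2H(q)\le\mathcal F(\chi).$$

There are at most $(n+1)^{|\mathcal A|^{|B|}}$ choices of $p$. Summing over them and using Markov's inequality, we get
$$\sum_\chi e^{-n\mathcal F(\chi)}\le\exp\bigl(C|\mathcal A|^{|B|}\log n\bigr)$$
with high probability. The lemma follows from the Gibbs inequality. ∎

For the next lemma we use the notation of Section 3. If $R=1$, put $Q_i=Q\circ P_i^*$ and
$$\mathcal E(Q)=\sum_i\|Q_i(f,g)-Q_i(g,f)\|.$$
If $R\ge2$, let $\Pi_0$ be the orthogonal projection corresponding to the ball of radius $R-1$, and put
$$\mathcal E(Q)=\|Q\circ\Pi_0\|+\sum_i\bigl\|Q|_{F_i}\bigr\|.$$

**Lemma A.2.** *Let $k\ge3$. If all $\beta_a$ are sufficiently small, then every real homogeneous polynomial $Q$ of degree $k$ satisfies*
$$\|Q\|\le C\Bigl(\sum_i\|\nabla_iQ-(\nabla_iQ)\circ\Pi_i\|+\|\nabla_wQ\|+\mathcal E(Q)\Bigr).$$

*Proof.* By (1), all the maps involved extend continuously to the compact set of parameters with $|m_a|^2=1/(d-1)$ and $\beta_a=0$. It is enough to show that, for these parameters, the right-hand side vanishes only when $Q=0$. So assume that it vanishes. In particular, $Q$ does not depend on $w$.

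*Case 1: $R=1$.* The coordinates of $E_i$ are $F_i$ and $m\sum_{j\ne i}F_j$, where $\sqrt{d-1}\,m$ acts as an orthogonal map of $\mathbb R^{2t}$. Put $S=\sum_jF_j$. Then $\nabla_iQ=G_i(F_i,S)$ for some polynomial map $G_i$.

For $i\ne j$, equality of mixed partial derivatives gives
$$\partial_SG_i(F_i,S)=\partial_SG_j(F_j,S)^{\mathsf T}.$$
Since $d\ge3$, the variables $F_i,F_j,S$ can be varied independently, so both sides depend only on $S$. Using three indices, we see that all the $\partial_SG_i$ are the same symmetric matrix function. This function is the Hessian of a polynomial $h$, and
$$Q=h(S)+\sum_ih_i(F_i)$$
with $h$ and the $h_i$ homogeneous of degree $k$.

Put $\Lambda=(d-1)m^*$. Then
$$Q_i(f,g)=h(f+\Lambda g)+h_i(f)+\sum_{j\ne i}h_j(m^*g).$$
This polynomial is symmetric in $f$ and $g$. Taking mixed derivatives, we get
$$\nabla^2h(f+\Lambda g)\,\Lambda=\Lambda^{\mathsf T}\,\nabla^2h(g+\Lambda f).$$
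The map $\Lambda$ is $\sqrt{d-1}$ times an orthogonal map, so $1-\Lambda^2$ is invertible. Thus $f+\Lambda g$ and $g+\Lambda f$ can be varied independently, and $\nabla^2h$ is constant. As $k\ge3$, this gives $h=0$.

Setting $g=0$ in the symmetry relation now yields $h_i(f)=\sum_{j\ne i}h_j(m^*f)$. For the supremum norm on the unit sphere, it follows that
$$\max_i\|h_i\|\le(d-1)^{1-k/2}\max_i\|h_i\|.$$
Hence every $h_i$ vanishes.

*Case 2: $R\ge2$.* Split $F_j$ orthogonally as $(a_j,b_j)$, where $a_j$ records the sums over groups of sibling leaves. The projection $\Pi_i$ annihilates $b_j$ for $j\ne i$, so $\nabla_iQ$ does not depend on $b_j$. Consequently, a monomial of $Q$ that contains a variable of $b_j$ contains only variables of $F_j$. Such monomials are absent because $Q|_{F_j}=0$. The remaining monomials involve only the $a_j$, and they are absent because $Q\circ\Pi_0=0$. ∎

The last lemma expresses the familiar threshold $\sqrt{2\log(1/r)}$ for detecting a signal that occurs with probability about $r$.

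**Lemma A.3.** *Let $x$ be a centered random vector in a fixed dimension $N$, with $\mathbb E|x|^2\le C$. Let $Z$ be an independent standard Gaussian vector, and put $I(r)=I(x;\sqrt r\,x+Z)$. For all sufficiently small $r_0$,*
$$\int_0^{r_0}\Bigl|I(r)-\mathbb E\min\Bigl(\frac{r|x|^2}2,\ \log\frac1r\Bigr)\Bigr|\,\frac{dr}{r^2}\le\frac{C'}{\sqrt{\log(1/r_0)}},$$
*where $C'$ depends only on $C$ and $N$.*

*Proof.* Write $s=\sqrt r\,x$ and $\ell=\log(1/r)$. We show that the absolute value is at most
$$C\bigl(r/\ell^2+\mathbb E[\,|s|;\ |s|^2\ge\ell\,]\bigr).\tag{12}$$
This suffices: in the integral of the second term, substitute $u=r|x|^2$ and use $u\ge\log(1/r_0)$.

*Upper bound.* Let $\phi$ be the standard Gaussian density. For every probability density $q$, the information $I(r)$ is at most the expected relative entropy of $\phi(\cdot-s)$ with respect to $q$. Take
$$q=(1-r/\ell^2)\,\phi+(r/\ell^2)\,q_1,\qquad q_1(y)\propto(1+|y|)^{-N-1}.$$
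Keeping only the first summand bounds the relative entropy by $|s|^2/2+2r/\ell^2$. When $|s|^2\ge2\ell$, keeping only the second bounds it by $\ell+C|s|$.

*Lower bound.* Let $L=\mathbb E\phi(\cdot-s)/\phi$, and put $g(v)=\mathbb E\log L(v+Z)$ for $v\in\mathbb R^N$. Then
$$I(r)=\mathbb E\bigl[|s|^2/2-g(s)\bigr].$$
Since $\mathbb Es=0$, Jensen's inequality and Taylor's formula give
$$e^{-Cr}\le L(y)\le1+Cre^{|y|^2/2}.$$
Using $\log(1+u)\le5u^{1/5}$, we get $\|\log L\|_{L^2(\gamma)}\le Cr^{1/5}$. We distinguish three ranges.

For $|v|\le1$, expand $g(v)=\int e^{\langle y,v\rangle-|v|^2/2}\log L\,d\gamma$. As $g(0)\le0$, this gives
$$g(v)\le\langle v,\nabla g(0)\rangle+Cr^{1/5}|v|^2,\qquad|\nabla g(0)|\le Cr^{1/5}.$$
Since $\mathbb Es=0$, we have $|\mathbb E[s;\,|s|\le1]|\le\mathbb E|s|^2\le Cr$. So this range contributes at most $Cr^{6/5}$ to $\mathbb Eg(s)$.

For $1<|v|^2<\ell$,
$$g(v)\le Cr^{1/5}\,\mathbb Ee^{|v+Z|^2/10}\le Cr^{1/5}e^{|v|^2/8}\le Cr^{3/40}.$$
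This range has probability $O(r)$, so it contributes at most $Cr^{1+3/40}$.

For $|v|^2\ge\ell$,
$$g(v)\le C+\mathbb E\bigl(|v+Z|^2/2-\ell\bigr)_+\le(|v|^2/2-\ell)_++C|v|.$$

Adding the three contributions proves (12). ∎

## References

[1] N. Anantharaman, Quantum ergodicity on regular graphs, *Comm. Math. Phys.* 353 (2017).

[2] Á. Backhausz, C. Bordenave and B. Szegedy, Typicality and entropy of processes on infinite trees, arXiv:2102.02653.

[3] Á. Backhausz and B. Szegedy, On the almost eigenvectors of random regular graphs, *Ann. Probab.* 47 (2019).

[4] B. Bollobás, *Random Graphs*, 2nd ed., Cambridge University Press, 2001. (Background on the configuration model.)

[5] M. V. Berry, Regular and irregular semiclassical wavefunctions, *J. Phys. A* 10 (1977).

[6] P. Bourgade, J. Huang and H.-T. Yau, Eigenvector statistics of sparse random matrices, *Electron. J. Probab.* 22 (2017).

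[7] S. Brooks and E. Lindenstrauss, Non-localization of eigenfunctions on large regular graphs, *Israel J. Math.* 193 (2013).

[8] E. Csóka, B. Gerencsér, V. Harangi and B. Virág, Invariant Gaussian processes and independent sets on regular graphs of large girth, *Random Structures Algorithms* 47 (2015).

[9] Y. Dekel, J. R. Lee and N. Linial, Eigenvectors of random graphs: nodal domains, *Random Structures Algorithms* 39 (2011).

[10] A. Dembo and T. McKenzie, The Gaussian wave for graphs of finite cone type, arXiv:2603.04386.

[11] Y. Elon, Eigenvectors of the discrete Laplacian on regular graphs: a statistical approach, *J. Phys. A* 41 (2008).

[12] S. Ganguly, T. McKenzie, S. Mohanty and N. Srivastava, Many nodal domains in random regular graphs, *Comm. Math. Phys.* 401 (2023).

[13] D. Guo, S. Shamai and S. Verdú, Mutual information and minimum mean-square error in Gaussian channels, *IEEE Trans. Inform. Theory* 51 (2005).

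[14] V. Harangi and B. Virág, Independence ratio and random eigenvectors in transitive graphs, *Ann. Probab.* 43 (2015), 2810–2840.

[15] Y. He, J. Huang and H.-T. Yau, Gaussian waves and edge eigenvectors of random regular graphs, preprint (2025).

[16] J. Huang and H.-T. Yau, Spectrum of random $d$-regular graphs up to the edge, *Comm. Pure Appl. Math.* 77 (2024).

[17] OpenAI, GOE bulk universality for fixed-degree random regular graphs, preprint (2026), github.com/openai/math.
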